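\documentclass[a4paper]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}

\newcommand{\BC}{\mathbb{C}}\newcommand{\BF}{\mathbb{F}}\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CF}{\mathcal{F}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}\newcommand{\CY}{\mathcal{Y}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Frac}{\mathrm{Frac}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\arith}{\mathrm{arith}}
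\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Fundamental groups of integral modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every congruence subgroup of $\SL_2(\BZ)$, we determine the maximal extension of its field of modular functions over $\Qb$ which is unramified at all valuations. It is finite, and it belongs to an explicit congruence subgroup. In particular the regular proper models of $X_0(N)$ and $X_1(N)$ over $\BZ$ are simply connected. We also compute the fundamental group of the modular curve $\CY(N)^{\arith}$, which Bost and Charles proved to be finite.
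\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a congruence subgroup of $\SL_2(\BZ)$ containing $-1$. Let $X_\Gamma$ be its modular curve over $\Qb$ and $F_\Gamma$ the function field of $X_\Gamma$. When the genus is positive, $X_\Gamma$ has infinitely many \'etale covers, but few of them stay \'etale over an integral model. The following is known.
\begin{itemize}
\item Abelian covers are governed by the finiteness theorem of Katz and Lang \cite{KL}. For $X_0(N)$ over $\BQ$ they correspond to subgroups of $\mu$-type of the Jacobian. These were determined by Mazur \cite{Ma} for $N$ prime, and by Vatsal \cite{Va} away from $2$ and the primes whose square divides $N$.
\item Ihara \cite{Ih} and Bost \cite{Bo} proved theorems of Lefschetz type, which show that certain arithmetic surfaces are simply connected.
\item For $N\geq3$, let $\CY(N)^{\arith}$ be the scheme over $\BZ$ which classifies elliptic curves $E$ with a symplectic isomorphism $\mu_N\times\BZ/N\BZ\simeq E[N]$. Bost and Charles proved that its \'etale fundamental group is finite (see \S9.3.4 of \cite{BC}).
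\end{itemize}
The last result does not identify the group, and it concerns one model over one base. Other rings of integers, and the classical moduli schemes over cyclotomic integers, are mentioned in \cite{BC} as a further application. So there remains the problem of determining the fundamental groups of integral models of modular curves. We solve it here for the stable model of every $X_\Gamma$ of genus at least two, for the classical moduli schemes, and for $\CY(N)^{\arith}$ over any ring of integers.

Write an element of $\SL_2(\Zh)$ as $g=(g_p,g^p)$, with $g_p$ its component at a prime $p$ and $g^p$ its component away from $p$. We call $g$ \emph{special} if it satisfies one of the following conditions:
\begin{itemize}
\item[(S1)] $\tr(g)\in\{0,1,-1\}$.
\item[(S2)] There is a prime $p$ such that $g\bmod p$ has an eigenvalue in $\BF_p$, and such that either $g^p=\pm1$, or $\tr(g^p)=0$ and $p\not\equiv1\pmod4$, or $\tr(g^p)=\pm1$ and $p\not\equiv1\pmod3$.
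\end{itemize}
Let $H$ be the closure of $\Gamma$ in $\SL_2(\Zh)$, let $H^*$ be the closed subgroup generated by the special elements of $H$, and put $\Gamma^*=\Gamma\cap H^*$.

\begin{thm}\label{A}
The subgroup $H^*$ is open and normal in $H$. The maximal algebraic extension of $F_\Gamma$ unramified at all valuations is $F_{\Gamma^*}$, and its Galois group is $H/H^*$. The same field is the maximal extension unramified at all valuations $v$ with $v(j)\geq0$.
\end{thm}

\begin{cor}\label{B}
\begin{enumerate}
\item If $X_\Gamma$ has genus at least two, then the fundamental group of its stable model over $\Zb$ is $H/H^*$.
\item For every $N$, all regular proper models over $\BZ$ of $X_0(N)$ and $X_1(N)$ are simply connected. So are the normalizations in these curves of the projective and the affine $j$-line over $\BZ$. For $X(N)$ over $\BQ(\zeta_N)$, the corresponding schemes have the fundamental group of $\Spec\BZ[\zeta_N]$.
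\item If $X_\Gamma$ is the non-split Cartan curve of prime level $p\geq5$, then $H/H^*$ is cyclic, and its order is the numerator of $(p+1)/12$.
\end{enumerate}
\end{cor}

The group $H/H^*$ need not be solvable (see Remark~\ref{A5}). The scheme $\CY(N)^{\arith}$ omits most of the components of the bad fibres, and for it the answer is different.

\begin{thm}\label{C}
For every $N\geq3$ we have
\[\pi_1(\CY(N)^{\arith})\simeq\BZ/N\BZ\times\BZ/(N,2)\BZ.\]
More generally, let $K$ be a number field, and let $m$ be the number of roots of unity in the maximal extension of $K$ unramified at all finite primes. Then $\pi_1(\CY(N)^{\arith}\otimes\CO_K)\simeq\Pi\rtimes\pi_1(\Spec\CO_K)$, where $\Pi$ has a normal cyclic subgroup of order $\gcd(m,\,N^2\cdot(N,2))$ with quotient $\BZ/N\BZ$.
\end{thm}

The proofs have three ingredients.
\begin{enumerate}
\item A cover which is unramified along the cusp $\infty$ in every characteristic is generated by a function with integral Fourier coefficients. So it is a congruence cover, by the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}. The deduction is short, and the depth of this step lies entirely in their theorem. The relation between their work and fundamental groups is already a theme of \cite{BC}.
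\item Inertia groups in the congruence tower are generated by special elements. The delicate case is a supersingular point. We treat it with the tame character of a formal group of height two, as in Serre \cite{Se}. The same computation underlies the stable reduction of $X(p)$ (see \cite{BW}).
\item Conversely, special elements are products of inertia elements. For this we show that the part of a semistable model lying over a supersingular point is a tree of curves of $p$-rank zero. For odd $p$, Weinstein \cite{We} has described this part explicitly. We derive what we need, for all $p$, from Carayol's theorem \cite{Ca}.
\end{enumerate}
Step (1) needs a cusp, so we obtain nothing for compact Shimura curves.

In \S2 we collect the results that we quote. Step (1) is carried out in \S3, and steps (2) and (3) in \S4. The last section contains the proofs of the statements above.

\medskip
\textbf{Notations}:

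$\Qb\subseteq\BC$ is the field of algebraic numbers and $\Zb$ its ring of integers. We put $\zeta_N=e^{2\pi i/N}$ and $q=e^{2\pi iz}$. All fundamental groups are \'etale.

$G=\SL_2(\Zh)$, and $G(N)$ is the kernel of reduction modulo $N$. For $a\in\Zh$ we put $T^a=\mat1a01$ and $U^a=\mat10a1$. We regard $\BZ_p$ as a factor of $\Zh$.

Valuations may have any rank. The ring of a valuation $v$ is $\CO_v$, with maximal ideal $\fm_v$.

\section{Preliminaries}
\subsection{}Let $F'/F$ be a Galois extension and $v$ a valuation of $F'$. Its inertia group is
\[I(v)=\{\sigma\in\Gal(F'/F)\mid \sigma f-f\in\fm_v\text{ for all }f\in\CO_v\}.\]
This is a closed subgroup, and it maps onto the inertia group in any Galois subextension. The valuations of $F'$ above a given valuation $w$ of $F$ are conjugate (see Chapters 3 and 5 of \cite{EP}). An algebraic extension of $F$ is \emph{unramified} at $w$ if the inertia groups above $w$ in its Galois closure are trivial. This property is preserved by composita and by extension of the valued field $(F,w)$.

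If $F$ is the function field of a normal integral scheme $\CX$, then a connected finite \'etale cover of $\CX$ gives an extension which is unramified at every valuation with a centre on $\CX$. Conversely, if $\CX$ is regular, its normalization in a finite extension unramified at all points of codimension one is \'etale over $\CX$. This is the purity theorem (\cite{SGA1}, X.3.1).

\subsection{}We take all algebraic extensions of $\Qb(j)$ inside the field of Puiseux series in $q$ over $\Qb$. The group $\Gal(\Qb/\BQ)$ acts on coefficients. Let $\CF$ be the maximal extension of $\Qb(j)$ which is unramified at the points $j\neq0,1728,\infty$, and whose ramification indices over $0$ and $1728$ divide $3$ and $2$ respectively. It is stable under $\Gal(\Qb/\BQ)$. By the Riemann existence theorem, its elements are the Fourier expansions of those modular functions for subgroups of finite index in $\SL_2(\BZ)$ which are algebraic over $\Qb(j)$. The coefficients of each lie in a number field.

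Put $F_N=F_{\pm\Gamma(N)}$ and $F_\infty=\bigcup_NF_N$. For a number field $K$, let $F_{N,K}$ be the subfield of $F_N$ of series with coefficients in $K$. We use the following standard facts (see \S6.2 of \cite{Sh}). We have $F_N=F_{N,K}\otimes_K\Qb$ and $F_{N,K}\subseteq\Frac(\CO_K[[q^{1/N}]])$. The Galois group of $F_\infty/\Qb(j)$ is $G/\{\pm1\}$, and we identify its subgroups with their preimages in $G$. If $\chi$ is the cyclotomic character, then
\begin{equation}\label{conj}
\sigma\mat abcd\sigma^{-1}=\mat a{\chi(\sigma)b}{\chi(\sigma)^{-1}c}d\qquad(\sigma\in\Gal(\Qb/\BQ)).
\end{equation}
Each maximal ideal $\fp$ of $\Zb$ defines the \emph{Gauss valuation} $v_\fp$ of $F_\infty$. On a series with integral coefficients, it is the minimum of the $\fp$-adic valuations of the coefficients. Note that $v_\fp(j)=0$.

\subsection{}Let $N$ be a multiple of $12$. Let $\CX(N)$ and $\CY(N)$ be the normalizations of the projective and the affine $j$-line over $\BZ$ in $F_{N,\BQ(\zeta_N)}$. Katz and Mazur prove the following (see Chapters 5, 9, 10 and 13 of \cite{KM}, in particular 10.9.1 and 13.7.6).
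\begin{description}
\item[KM1] $\CX(N)$ is regular. The scheme $\CY(N)$ classifies elliptic curves $E$ with a Drinfeld basis $\phi:(\BZ/N\BZ)^2\rightarrow E[N]$ of determinant $\zeta_N$, and $g\in G$ acts by $\phi\mapsto\phi\circ g^{-1}$.
\item[KM2] The cusps extend to pairwise disjoint sections over $\BZ[\zeta_N]$, whose union is the complement of $\CY(N)$.
\item[KM3] Let $p^n>1$ divide $N$ exactly. A geometric fibre in characteristic $p$ is reduced. Its irreducible components are smooth, they are indexed $G$-equivariantly by $\BP^1(\BZ/p^n\BZ)$, and each of them contains all supersingular points.
\end{description}

\subsection{}Our global input is the following theorem.

\begin{thm}[\cite{CDT}, Theorem 1.0.1]\label{UBD}
Let $f$ be holomorphic on the upper half-plane, modular of integral weight for a subgroup of finite index in $\SL_2(\BZ)$, and meromorphic at the cusps. If $f\in\BZ[[q^{1/n}]]$ for some $n$, then $f$ is modular for a congruence subgroup.
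\end{thm}

The passage to algebraic coefficients is also noted in \cite{CDT}. We recall it in the form that we need.

\begin{cor}\label{UBD2}
Let $f\in\CF$ be integral over $\Qb[j]$. If $f\in\CO_K((q^{1/n}))$ for a number field $K$, then $f\in F_\infty$.
\end{cor}
\begin{proof}
We may assume that $K/\BQ$ is Galois. For $\omega\in\CO_K$, the series $f_\omega=\sum_{\sigma\in\Gal(K/\BQ)}\sigma(\omega f)$ lies in $\CF$ and has coefficients in $\BZ$. It is integral over $\Qb[j]$, hence holomorphic on the upper half-plane. Theorem~\ref{UBD}, applied to the product of $f_\omega$ with a power of the discriminant form, gives $f_\omega\in F_\infty$. Finally, $f$ is a $K$-linear combination of the $f_\omega$.
\end{proof}

\section{Covers unramified along the cusp $\infty$}

\begin{prop}\label{congruence}
Let $F'/F_\Gamma$ be a finite extension which is unramified at the non-cuspidal points of $X_\Gamma$ and at $v_\fp$ for every $\fp$. Then $F'\subseteq F_\infty$.
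\end{prop}
\begin{proof}
Passing to a Galois closure and a compositum, we may assume that $F_\Gamma=F_N$ and that $F'/F_N$ is Galois, with group $D$. Clearly $F'\subseteq\CF$. Choose a generator $f$ of $F'$ which is integral over $\BZ[j]$. Choose a multiple $n$ of $N$ and a number field $K$ such that $f\in K((q^{1/n}))$ and $F_{N,K}(f)/F_{N,K}$ is Galois with group $D$.

We first enlarge $K$ so that this last extension is unramified at every $v_\fp$. The discriminant of the minimal polynomial of $f$ is a nonzero element of $\CO_K((q^{1/N}))$, so only finitely many primes of $K$ need attention. Above each of them choose one $\fp$, and an extension $v$ of $v_\fp$ to $F'$. For every $\sigma\neq1$ in $D$ there is some $y\in\CO_v$ with $\sigma y-y\notin\fm_v$. Let $L/K$ be a finite Galois extension such that $F_{N,L}(f)$ contains these finitely many elements $y$. Then $F_{N,L}(f)/F_{N,L}$ is unramified at the chosen $v_\fp$. It is also unramified at their conjugates, because $\Gal(L/K)$ fixes $f$. We replace $K$ by $L$.

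Put $t=q^{1/n}$, $S=\CO_K[[t]]$ and $Q=\Frac(S)$. We claim that the Galois extension $Q(f)/Q$ is unramified at every prime $\fr$ of height one in $S$.
\begin{itemize}
\item If $\fr=(t)$, then $\fr$ splits completely, since $f$ lies in the completion $K((t))$.
\item If $\fr$ contains a rational prime, then its valuation restricts on $F_{N,K}$ to some $v_\fp$.
\item Otherwise its valuation is trivial on $K$ and non-negative on $j\in S[1/t]$. So its restriction to $F_{N,K}$ is either trivial or given by a non-cuspidal point.
\end{itemize}
This proves the claim. Since $S$ is regular, its normalization $S'$ in $Q(f)$ is finite \'etale over $S$.

Now $S'\subseteq K[[t]]$, and setting $t=0$ gives a homomorphism of $S$-algebras $S'\rightarrow\CO_K$. As $S$ is $t$-adically complete, this lifts to a homomorphism $S'\rightarrow S$. Since $S'$ is a domain, it follows that $S'=S$. Hence $f\in Q$. As $f$ is integral over the normal ring $S[1/t]$, we get $f\in\CO_K((t))$, and Corollary~\ref{UBD2} applies.
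\end{proof}

\section{Inertia groups in the congruence tower}
\subsection{}\label{centre}Let $v$ be a valuation of $F_\infty$, and let $I(v)\subseteq G$ be its inertia group. Let $k$ be an algebraic closure of the residue field. By properness, $v$ defines compatible points $x_N\in\CX(N)(k)$, and these are fixed by $I(v)$.

If $v(j)<0$, then by (KM2) each $x_N$ lies on a unique cuspidal section. So $I(v)$ is contained in a conjugate of $\pm T^{\Zh}$.

If $v(j)\geq0$, then the $x_N$ come from an elliptic curve $E$ over $k$ and a surjection $\phi:\Zh^2\rightarrow\varprojlim E[N](k)$. Since $\Aut(E)$ is finite, for every $g\in I(v)$ there is some $\alpha\in\Aut(E)$ such that
\begin{equation}\label{fix}
\phi\circ g=\alpha\circ\phi.
\end{equation}
In characteristic zero, $g$ is thus a matrix of $\alpha$. In characteristic $p$ the same holds for $g^p$. If moreover $E$ is ordinary, then $g_p$ preserves the line $\ker(\phi)\subseteq\BZ_p^2$, and acts on the quotient by a root of $X^2-\tr(\alpha)X+1$. Hence $\tr(g)=\tr(\alpha)$ unless $E$ is supersingular.

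\begin{lem}\label{gauss}
If $\fp$ lies above $p$, then $I(v_\fp)=\pm T^{\BZ_p}$.
\end{lem}
\begin{proof}
An element of $T^{\BZ_p}$ multiplies Fourier coefficients by roots of unity of $p$-power order, so it lies in $I(v_\fp)$. The residue of $j$ is transcendental over $\BF_p$, so $E$ is ordinary and $\Aut(E)=\{\pm1\}$. By the above, $I(v_\fp)$ is contained in a conjugate of $\pm T^{\BZ_p}$. This conjugate contains $T^{\BZ_p}$, hence equals $\pm T^{\BZ_p}$.
\end{proof}

\begin{lem}\label{tame}
In the situation of \eqref{fix}, suppose that $E$ is supersingular in characteristic $p$, and that $g\bmod p$ has no eigenvalue in $\BF_p$. Then $\tr(g_p)\equiv\tr(\alpha)\pmod p$.
\end{lem}
\begin{proof}
Take $N=12p$. Let $A\subseteq\CO_v$ be the local ring of $\CY(N)$ at the centre of $v$, and $(\CE,\Phi)$ the universal pair over $A$. Choose a Weierstrass equation for $\CE$, with parameter $z=-x/y$ at the origin. Identify $\BF_p^2$ with the $p$-torsion of $(\BZ/N\BZ)^2$. For $u\in\BF_p^2$ the point $\Phi(u)$ reduces to the origin, so $z_u=z(\Phi(u))$ lies in the maximal ideal of $A$. We have:
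\begin{itemize}
\item[(a)] $z_{u+u'}-z_u-z_{u'}\in(z_u,z_{u'})^2$;
\item[(b)] $\prod_{u\neq0}z_u\in pA^\times$;
\item[(c)] $g(z_u)-a\,z_{gu}\in(z_{gu})^2$, where $a\in A^\times$ does not depend on $u$, and its residue $\bar a$ is a root of $X^2-\tr(\alpha)X+1$.
\end{itemize}
By faithful flatness these can be checked in the completion of $A$, which is a domain. There (a) follows from the formal group law. The series $[p](z)$ has Weierstrass degree $p^2$ and the distinct roots $z_u$, and its linear term gives (b). For (c), the base change of $(\CE,\Phi)$ by the automorphism $g$ of $A$ is isomorphic to $(\CE,\Phi\circ g)$. On formal groups this isomorphism has the form $z\mapsto az+\cdots$. Since $g$ acts trivially on the residue field, it reduces to an automorphism of $E$. This automorphism is $\alpha^{\pm1}$, by \eqref{fix} and the rigidity of the level structure away from $p$. So (c) holds.

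By (c), the function $u\mapsto v(z_u)$ is invariant under $g$. By (a), the vectors at which it exceeds its minimum form a proper subgroup of $\BF_p^2$. As $g$ preserves no line, this subgroup is zero. So (b) gives $v(z_u)=v(\varpi)$ for all $u\neq0$, where $\varpi\in\Zb$ satisfies $\varpi^{p^2-1}=p$. By (a) again,
\[\theta:\BF_p^2\rightarrow k,\qquad u\mapsto z_u/\varpi\bmod\fm_v\]
is a nonzero additive map. Now $g$ lies in $I(v)$ and fixes the constant $\varpi$, so (c) gives $\theta(u)=\bar a\,\theta(gu)$. Hence $\bar a^{-1}$ is an eigenvalue of $g\bmod p$, and $\tr(g_p)=\bar a+\bar a^{-1}=\tr(\alpha)$ in $k$.
\end{proof}

\begin{prop}\label{upper}
Let $\ell$ be a prime. If $g\in I(v)$ topologically generates a pro-$\ell$ group, then $g$ is special.
\end{prop}
\begin{proof}
If $v(j)<0$, then $g$ is conjugate to $\pm T^a$ with $a\in\BZ_\ell$, and (S2) holds at $\ell$. So assume $v(j)\geq0$, and take $E$ and $\alpha$ as in \eqref{fix}. Recall that either $\alpha=\pm1$ or $\tr(\alpha)\in\{0,\pm1\}$.
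\begin{itemize}
\item Suppose that $E$ is not supersingular. Then $\tr(g)=\tr(\alpha)$. So (S1) holds if $\alpha\neq\pm1$, and (S2) holds if $\alpha=\pm1$.
\item Suppose that $E$ is supersingular in characteristic $p$, and that $g\bmod p$ has an eigenvalue in $\BF_p$. If $\alpha\neq\pm1$, then $p$ does not split in $\BQ(\alpha)$. So (S2) holds in any case.
\item In the remaining case $g\bmod p$ is not unipotent, so $\ell\neq p$. Then $g_p$ and $\alpha$ both have finite order a power of $\ell$. Their eigenvalues have the same reductions by Lemma~\ref{tame}, so they are equal. Thus $\tr(g)=\tr(\alpha)$ and $\alpha\neq\pm1$, and (S1) holds.\qedhere
\end{itemize}
\end{proof}

\subsection{}We now produce inertia elements from fixed points. Let $\CO$ be the localization of $\Zb$ at a maximal ideal above $p$. By a model we mean a projective flat model over $\CO$, defined over some number field.

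\begin{lem}\label{point}
Let $\CZ$ be a model, with reduced special fibre $Z$, of a smooth projective curve $X$ over $\Qb$. Let $g$ be an $\CO$-automorphism of $\CZ$ of finite order which fixes a closed point $y$ of $Z$. Suppose that $g$ preserves a branch of $Z$ at $y$, or that $\CZ$ is semistable. Then $g$ lies in the inertia group of a valuation of $\Qb(X)$ centred at $y$.
\end{lem}
\begin{proof}
Suppose that $g$ preserves a branch, lying on a component $C$. As $\CZ$ is smooth at the generic point of $C$, the local ring there is a valuation ring with residue field $\Fb_p(C)$. Compose its valuation with the order of vanishing on the branch. The resulting valuation is preserved by $g$. Its residue field is that of $\CO$, on which $g$ acts trivially.

It remains to treat a node, with local equation $st=a$. The ideal $(s,t)$ defines the non-smooth locus, so $(s,t,\sqrt a)$ defines a $g$-stable subscheme supported at $y$. Its blow-up is a semistable model in which the fibre over $y$ is a projective line. Then $g$ has a fixed point on this line, and the first case applies.
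\end{proof}

Let $N$ be a multiple of $12p$. There is a minimal semistable model $\CZ$ dominating $\CX(N)\otimes\CO$, namely the stable hull of \cite{Li}. By uniqueness $G$ acts on it. Let $Z$ and $X_s$ be the special fibres of these two models. For a closed point $x$ of $X_s$, let $Z_x$ be its reduced preimage in $Z$. As $X_s$ is reduced, $\CX(N)\otimes\CO$ is normal. So $Z_x$ is connected, by Zariski's connectedness theorem.

\begin{prop}\label{tree}
Either $Z_x$ is a point, or its dual graph is a tree and its components have $p$-rank zero.
\end{prop}
\begin{proof}
Assume that $Z_x$ is a curve. Put $K=\BQ_p(\zeta_N)$, and let $L/K$ be a finite extension over which $\CZ$ and $x$ are defined. Let $I_K$ and $I_L$ be the inertia groups, and $r$ the cardinality of the residue field of $L$. Fix a prime $\ell\neq p$ and take cohomology with coefficients in $\Qb_\ell$. Let $W$ be the first cohomology group of the geometric generic fibre. We have specialization maps
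\[H^1(X_s)\rightarrow H^1(Z)\rightarrow W.\]
For a semistable model, and also for a regular model with reduced fibres, $\Pic^0$ is the identity component of the N\'eron model of the Jacobian (\cite{BLR}, 9.5/4 and 9.7/2). Hence the second map is an isomorphism onto $W^{I_L}$ (see \cite{SGA7}, IX, \S2), and by (KM1) and (KM3) the composite has image $W^{I_K}$.

The restriction $H^1(Z)\rightarrow H^1(Z_x)$ is surjective, because $\Pic^0(Z)\rightarrow\Pic^0(Z_x)$ is. It kills the image of $H^1(X_s)$, because $Z_x$ maps to a point. Thus $H^1(Z_x)$ is a quotient of $W^{I_L}/W^{I_K}$.

The module $W$ is a direct summand of a sum of two-dimensional representations $\rho_\pi$, where $\pi$ is cuspidal of weight two and has a vector fixed by the principal congruence subgroup of level $N$. By Carayol's theorem \cite{Ca}, the Weil--Deligne representation of $\rho_\pi$ at $p$ corresponds to $\pi_p$ under the local Langlands correspondence. There are two cases.
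\begin{itemize}
\item Suppose that $\pi_p$ embeds in a representation induced from two characters. The fixed vector forces both characters to be trivial on $1+N\BZ_p$. By local class field theory, $I_K$ then acts unipotently on $\rho_\pi$. So $\rho_\pi^{I_L}=\rho_\pi^{I_K}$.
\item Suppose that $\pi_p$ is supercuspidal. Then the Weil group of $\BQ_p$ acts irreducibly, with finite inertial image. So a power of a geometric Frobenius element of $L$ acts as a scalar. The determinant of this Frobenius element is $r$ times a root of unity, so its eigenvalues are $\sqrt r$ times roots of unity.
\end{itemize}
Hence every eigenvalue of Frobenius on $H^1(Z_x)$ is $\sqrt r$ times a root of unity. A cycle in the dual graph would contribute a root of unity, and a component of positive $p$-rank would contribute a unit at some place above $p$. So neither exists.
\end{proof}

\begin{cor}\label{wild}
If $g\in G/G(N)$ has $p$-power order and fixes $x$, then $g$ fixes a point of $Z_x$.
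\end{cor}
\begin{proof}
We may assume that $Z_x$ is a curve. An automorphism of a finite tree preserves an edge or a vertex. In the first case $g$ fixes a node. In the second it acts on a smooth curve $C$ of $p$-rank zero. Let $P$ be the group which it generates in $\Aut(C)$. We may assume $P\neq1$. If $s$ is the $p$-rank of $C/P$, the Deuring--Shafarevich formula (see \cite{Su}) reads
\[-1=|P|\cdot(s-1)+\sum_{y\in C}(|P_y|-1).\]
An orbit of size $d$ contributes $|P|-d$ to the sum. So the number of fixed points is $1$ modulo $p$.
\end{proof}

\begin{prop}\label{lower}
Let $g\in G$ be special. For every sufficiently divisible $N$, the image of $g$ in $G/G(N)$ is a product of two of its powers, each lying in the inertia group of some valuation $v$ of $F_N$ with $v(j)\geq0$.
\end{prop}
\begin{proof}
Suppose that $g$ satisfies (S1). Choose an elliptic curve $E$ over $\Qb$ with an automorphism $\alpha$ of the same trace. Since $\BZ[\alpha]$ is a maximal order, both the Tate module of $E$ and $\Zh^2$, on which $\alpha$ acts as $g$, are free of rank one over $\BZ[\alpha]\otimes\Zh$. So there is a level $N$ structure $\phi$ with $\phi\circ g=\alpha\circ\phi$. After applying an automorphism of $\Qb$, it has determinant $\zeta_N$. Thus $g$ fixes a non-cuspidal point of $X(N)$, and lies in its inertia group.

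Suppose that $g$ satisfies (S2) at $p$, and let $12p$ divide $N$. By the congruence conditions on $p$, there is a supersingular curve $E$ over $\Fb_p$ with an automorphism $\alpha$ such that $\tr(\alpha)=\tr(g^p)$. As before, there is a level structure away from $p$ which carries $g^p$ to $\alpha$. Extending it by zero on the $p$-part gives a Drinfeld basis $\phi$ with $\phi\circ g=\alpha\circ\phi$. Choose a homomorphism $\Zb\rightarrow\Fb_p$ sending $\zeta_N$ to the determinant of $\phi$, and let $\CO$ be the localization at its kernel. Then $x=(E,\phi)$ is a supersingular point of $X_s$ fixed by $g$.

In $G/G(N)$ write $g=g'g''$, where $g'$ and $g''$ are powers of $g$, of $p$-power order and of order prime to $p$ respectively. Both fix $x$. For $g'$ we apply Corollary~\ref{wild}, and then Lemma~\ref{point} to $\CZ$. The component of $g''$ at $p$ has order dividing $p-1$, so it is diagonalizable. By (KM3), $g''$ preserves a smooth component of $X_s$ through $x$, and we apply Lemma~\ref{point} to $\CX(N)\otimes\CO$. Both valuations have centre $x$ on $\CX(N)\otimes\CO$, so they satisfy $v(j)\geq0$.
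\end{proof}

\section{Proofs of the main results}
\subsection{}For $N\geq3$, let $R_N$ be the closed normal subgroup of $G(N)$ generated by $T^N$, and put $\Pi_N=G(N)/R_N$.

\begin{lem}\label{group}
The image of $U^N$ in $\Pi_N$ generates a normal subgroup $C$ of order $N^2\cdot(N,2)$, and $\Pi_N/C\simeq\BZ/N\BZ$. The group $\Pi_N$ is generated by $C$ and the images of diagonal matrices. In particular $R_N$ is open.
\end{lem}
\begin{proof}
The group $R_N$ is the product of its components at the primes, so we work in $\SL_2(\BZ_p)$. If $p\nmid N$, the conjugates of $T^{\BZ_p}$ generate $\SL_2(\BZ_p)$. Suppose $p\mid N$. Put $M=N^2$, and write $G_p(n)$ for the kernel of reduction modulo $n$ in $\SL_2(\BZ_p)$. If $p^2\mid n$, this is a pro-$p$ group with Frattini subgroup $G_p(pn)$.

The map $\mat abcd\mapsto\mat a{Nb}{c/N}d$ identifies $G_p(N)$ with
\[B=\{\mat abcd\in\SL_2(\BZ_p)\mid a\equiv d\equiv1\ (\mathrm{mod}\ N),\ b\equiv0\ (\mathrm{mod}\ M)\}.\]
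It sends $T^N$ to $T^M$ and $U^N$ to $U$. The image $R$ of the $p$-component of $R_N$ is topologically generated by the matrices
\[1+M\begin{pmatrix}-ac&a^2\\-c^2&ac\end{pmatrix},\]
where $(a,c)$ runs over the first columns of elements of $B$. Here $a$ is a unit, and the pairs $(1,0)$ and $(1,\pm1)$ occur. Clearly $R\subseteq G_p(M)$.

If $p$ is odd, these three pairs give a basis of $G_p(M)/G_p(pM)$, so $R=G_p(M)$. If $p=2$, the image of $R$ in $G_2(M)/G_2(4M)\simeq\mathfrak{sl}_2(\BZ/4\BZ)$ consists of the $\mat xyz{-x}$ with $x\equiv z\pmod2$. So $R$ contains $G_2(2M)$, has index two in $G_2(M)$, and does not contain $U^M$.

In both cases $G_p(M)$ is generated by $R$ and $U^M$, and the order of $U$ modulo $R$ is the $p$-part of $N^2\cdot(N,2)$. The group $B/G_p(M)$ is lower triangular. Hence $B/R$ is generated by $U$ and the diagonal matrices, which normalize $U^{\BZ_p}$. Its quotient by the image of $U^{\BZ_p}$ is $(1+N\BZ_p)/(1+N^2\BZ_p)\simeq\BZ_p/N\BZ_p$.
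\end{proof}

\subsection{Proof of Theorem~\ref{A}}The set of special elements is stable under conjugation, so $H^*$ is normal in $H$. It contains $-1$. If $G(N)\subseteq H$ with $N\geq3$, then $H^*$ contains $T^{N\BZ_p}$ for every $p$. So it contains $R_N$, and is open by Lemma~\ref{group}.

Let $v$ be a valuation of $F_\infty$. Every element of $I(v)\cap H$ is the convergent product of its pro-$\ell$ parts. These lie in $I(v)\cap H$, and they are special by Proposition~\ref{upper}. Hence $I(v)\cap H\subseteq H^*$, so $F_{\Gamma^*}/F_\Gamma$ is unramified at all valuations.

Conversely, let $F'/F_\Gamma$ be a finite Galois extension unramified at all $v$ with $v(j)\geq0$. By Proposition~\ref{congruence}, it is the fixed field of an open normal subgroup $H'$ of $H$. Let $g\in H$ be special, and apply Proposition~\ref{lower} with an $N$ such that $G(N)\subseteq H'$. The two powers of $g$ obtained there lie in $H/G(N)$, and they map to inertia groups of $F'/F_\Gamma$ which are trivial. So $g\in H'$. Therefore $H^*\subseteq H'$, that is, $F'\subseteq F_{\Gamma^*}$.\qed

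\subsection{Proof of Corollary~\ref{B}}(1) The stable model $\CX$ of $X_\Gamma$ is normal and proper over $\Zb$. So $\pi_1(\CX)$ is a quotient of $H/H^*$ by Theorem~\ref{A}. The group $H/H^*$ acts on the stable model $\CX^*$ of $X_{\Gamma^*}$. If a nontrivial element had a fixed point, it would have a closed one, and Lemma~\ref{point} would place it in an inertia group. This contradicts Theorem~\ref{A}, so the action is free. Then $\CX^*$ is finite \'etale over its quotient. The quotient is therefore a stable model of $X_\Gamma$, so it is $\CX$.

(2) For these curves $H=\pm\prod_pH_p$. If $p\mid N$, then $H_p$ is upper triangular modulo $p$. If $p\nmid N$, then $H_p=\SL_2(\BZ_p)$ is generated by unipotent elements. So $H^*=H$.

Let $\CX$ be one of the schemes in question, and let $K$ be $\BQ$ or $\BQ(\zeta_N)$ accordingly. Every valuation with $v(j)\geq0$ has a centre on $\CX$. By Theorem~\ref{A}, a connected finite \'etale cover of $\CX$ has function field $L\cdot K(\CX)$, for some finite extension $L/K$. The Tate curve at a $K$-rational cusp gives a dominant morphism $\Spec\Frac(\CO_K[[q^{1/N}]])\rightarrow\CX$. The valuation of this field attached to any prime of $K$ has a centre on $\CX$, so it is unramified in the compositum with $L$. Hence $L/K$ is unramified at all finite primes, and the cover is $\CX\otimes_{\CO_K}\CO_L$. Conversely, every such base change is connected and \'etale.

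(3) Here $H$ is the preimage of a non-split torus $C_0$ of $\SL_2(\BF_p)$, which is cyclic of order $p+1$. As in (2), $G(p)\subseteq H^*$. The only elements of $C_0$ with an eigenvalue in $\BF_p$ are $\pm1$. So the image in $C_0$ of a special element is $\pm1$ or has trace in $\{0,\pm1\}$, and its order divides $12$. Conversely, an element of $C_0$ of order $3$ or $4$ lifts to an element of $H$ of trace $-1$ or $0$. Hence $H/H^*=C_0/C_0[12]$.\qed

\begin{remark}\label{A5}
Let $\Gamma$ consist of the matrices which are $\pm1$ modulo $13$ and lie in a fixed binary icosahedral subgroup modulo $59$. Elements of $H$ have trace $\pm2$ modulo $13$, and $13\equiv1\pmod{12}$. So every special element of $H$ satisfies (S2) with $g^p=\pm1$. No non-central element of the binary icosahedral group has order dividing $58$. It follows that $H/H^*$ is the alternating group $A_5$.
\end{remark}

\subsection{Proof of Theorem~\ref{C}}The scheme $\CY(N)^{\arith}$ is smooth over $\BZ$ with geometrically irreducible fibres (see \S2.5 of \cite{Ka}). Put $\CY=\CY(N)^{\arith}\otimes\CO_K$. The Tate curve over $\BZ((q^{1/N}))$ identifies the function field of $\CY$ with $F_{N,K}$, and the valuations of its closed fibres with the restrictions of the $v_\fp$. By purity, $\pi_1(\CY)=\Gal(\Omega/F_{N,K})$, where $\Omega$ is the maximal extension unramified at the non-cuspidal points and at all the $v_\fp$.

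Since $N\geq3$, the extension $F_\infty/F_N$ has group $G(N)$ and is unramified at the non-cuspidal points. By Lemma~\ref{gauss}, its inertia group at $v_\fp$ is $T^{N\BZ_p}$. Let $F^\circ$ be the fixed field of $R_N$. By Proposition~\ref{congruence}, $F^\circ$ is the maximal extension of $F_N$ unramified at the non-cuspidal points and at all the $v_\fp$. In particular $\Omega\subseteq F^\circ$. By \eqref{conj} the field $F^\circ$ is stable under the action on coefficients, and
\[\Gal(F^\circ/F_{N,K})=\Pi_N\rtimes\Gal(\Qb/K).\]

Let $I_\fp\subseteq\Gal(\Qb/K)$ be the inertia group of $\fp$. The inertia group of $v_\fp$ in the semidirect product contains $I_\fp$, projects into $I_\fp$, and meets $\Pi_N$ trivially. So it equals $I_\fp$. Let $I$ be the closed subgroup generated by all the $I_\fp$. It follows that
\[\pi_1(\CY)=\Pi\rtimes\pi_1(\Spec\CO_K),\]
where $\Pi$ is the largest quotient of $\Pi_N$ on which $I$ acts trivially.

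By \eqref{conj}, an element $\sigma\in I$ fixes the diagonal matrices and raises the elements of $C$ to the power $\chi(\sigma)^{-1}$. The elements $\chi(\sigma)-1$ generate the closed ideal $m\Zh$, by the definition of $m$. So Lemma~\ref{group} gives $\Pi=\Pi_N/C^m$, which has the stated structure.

Finally let $K=\BQ$. Then $\pi_1(\Spec\BZ)=1$ and $m=2$, so $\Pi$ has order $N\cdot(N,2)$. The surjective homomorphism
\[G(N)\rightarrow\BZ/N\BZ\times\BZ/(N,2)\BZ,\qquad\mat abcd\mapsto\Big(\frac{a-1}N,\ \frac cN\Big)\]
kills $T^N$ and $U^{2N}$. So it factors through $\Pi$, and the induced map is an isomorphism by comparison of orders.\qed

\begin{remark}
For $N=3$, the scheme $\CY(3)^{\arith}$ is the base $\Spec\BZ[s,(s^3-27)^{-1}]$ of the Hesse pencil. Its universal cover is defined by Shanks' cubic $x^3-sx^2-(s+3)x-1$, whose discriminant is the unit $(s^2+3s+9)^2$.
\end{remark}

\begin{thebibliography}{99}
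\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem{Bo} J.-B. Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 241--312.
\bibitem{BC} J.-B. Bost and F. Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.
\bibitem{BW} I. Bouw and S. Wewers, \emph{Stable reduction of modular curves}, in: Modular curves and abelian varieties, Progr. Math. 224, Birkh\"auser, 2004, 1--22.
\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025); arXiv:2109.09040.
\bibitem{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 409--468.
\bibitem{EP} A. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.
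\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.
\bibitem{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 I), Lecture Notes in Math. 288, Springer, 1972.
\bibitem{Ih} Y. Ihara, \emph{Horizontal divisors on arithmetic surfaces associated with Belyi uniformizations}, in: The Grothendieck theory of dessins d'enfants, Cambridge Univ. Press, 1994, 245--254.
\bibitem{Ka} N. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976), 459--571.
\bibitem{KL} N. Katz and S. Lang, \emph{Finiteness theorems in geometric classfield theory}, Enseign. Math. 27 (1981), 285--319.
\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton Univ. Press, 1985.
\bibitem{Li} Q. Liu, \emph{Stable reduction of finite covers of curves}, Compos. Math. 142 (2006), 101--118.
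\bibitem{Ma} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.
\bibitem{Se} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.
\bibitem{Sh} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton Univ. Press, 1971.
\bibitem{Su} D. Subrao, \emph{The $p$-rank of Artin--Schreier curves}, Manuscripta Math. 16 (1975), 169--193.
\bibitem{Va} V. Vatsal, \emph{Multiplicative subgroups of $J_0(N)$ and applications to elliptic curves}, J. Inst. Math. Jussieu 4 (2005), 281--316.
\bibitem{We} J. Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016), 459--526.
\end{thebibliography}

\end{document}
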